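\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\RP}{{\bf RP}}
\newcommand{\CP}{{\bf CP}}
\newcommand{\rat}{{\bf rat}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\db}{\bar\partial}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cK}{{\mathcal K}}

\begin{document}

\title[Spaces of rational loops]{Spaces of rational loops on a\\ rationally connected variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the rational loops on a smooth real projective variety have the weak homotopy type of the loop space of its real locus, for every basepoint, exactly when the variety is rationally connected. In that case the filtration by degree agrees with the filtration by length up to a constant factor. If the real locus has finite fundamental group, the loop space is approximated in a range of dimensions which is linear in the degree.
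\end{abstract}

\maketitle

\section{Introduction.}

It has recently become known that every loop on the real locus of a rationally connected variety is a limit of rational loops. We will show that the rational loops carry the whole homotopy type of the loop space, and we will find, up to a constant factor, the degree needed to realize any given family of loops.

The model is Mostovoy's real counterpart of Segal's theorem \cite{Seg} on rational maps $\CP^1\to\CP^m$.

\begin{thm}{\rm\cite{Mos}}\label{thm:mos}
Let $m>1$. The space of based rational loops on $\RP^m$ of degrees $n,n-2,\dots$ is included in a component of $\Omega\RP^m$ by a homotopy equivalence up to dimension $n(m-1)$.
\end{thm}

There are extensions to other sources and to toric targets \cite{AKY,KY}; their degree estimates use explicit descriptions of the maps by polynomials. For general targets much less is known. Density of rational loops was proved for rational varieties by Bochnak and Kucharz \cite{BK}. Benoist and Wittenberg \cite{BW} asked whether it holds for all rationally connected varieties, a class which contains all unirational and all Fano varieties. Wu \cite{Wu} has shown that it does, building on the complex approximation theorem of Du, Guo and Xie \cite{DGX}. He also bounds the degree in terms of the accuracy, with constants depending on the loop. Over $\C$, Beraldo \cite{Ber} has proved a version of the conjecture of Cohen, Jones and Segal \cite{CJS}: after infinite stabilization, the rational curves through a very general point give the double loop space. That statement contains no estimate of the degree.

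Let $X\subset\CP^N$ be a smooth connected projective variety defined over $\R$, with real locus $M$ and a basepoint $x_0\in M$. We call $X$ rationally connected if two general complex points lie on a complex rational curve. Let $\Omega M$ be the space of continuous maps $\RP^1\to M$ sending $\infty$ to $x_0$. Let $\Omega_L$ be the subspace of loops of length at most $L$, a real projective line having length $\pi$.

\begin{defn}
The space $\rat_n$ consists of the holomorphic maps $u:\CP^1\to X$ of degree at most $n$ which commute with conjugation and send $\infty$ to $x_0$. Let $\cK_{n,\Lambda}$ be the subset where $|du|\le\Lambda$ within chordal distance $1/\Lambda$ of $\RP^1$. It is compact for uniform convergence on $\RP^1$. We give $\rat_n=\bigcup_\Lambda\cK_{n,\Lambda}$ and $\rat_\infty=\bigcup_n\rat_n$ the direct limit topologies.
\end{defn}

Thus a compact family in $\rat_n$ is continuous when it is jointly continuous on a complex neighbourhood of $\RP^1$. As in \cite{Mos}, the degree may drop at conjugate pairs of points. (The topology is finer than the uniform one used there.) By Crofton's formula $\rat_n\subset\Omega_{\pi n}$. Our main result reverses this inclusion up to homotopy.

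\begin{thm}\label{thm:main}
For rationally connected $X$ there is a constant $C$ with the following property. Let $n\ge1$, let $(Y,Y_0)$ be a finite CW pair, and let $\gamma:Y\to\Omega_{\pi n}$ be a map which restricts to a continuous map $Y_0\to\rat_n$. Then $\gamma$ is homotopic in $\Omega_{Cn}$, relative to $Y_0$, to a continuous map $Y\to\rat_{Cn}$.
\end{thm}

The constant depends neither on the family nor on the dimension of $Y$. This has two consequences.

\begin{thm}\label{thm:limit}
The inclusion $\rat_\infty\to\Omega M$ is a weak homotopy equivalence for every basepoint if and only if $X$ is rationally connected.
\end{thm}

\begin{thm}\label{thm:range}
Let $X$ be rationally connected and let $\pi_1(M,x_0)$ be finite. There is a constant $C$ such that for all $n\ge1$ and $k\le n$:

{\rm a)} the map $\pi_k\rat_{Cn}\to\pi_k\Omega M$ is onto;

{\rm b)} two elements of $\pi_k\rat_n$ which become equal in $\Omega M$ become equal in $\rat_{Cn}$.

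The same holds for homology.
\end{thm}

\begin{rem}
Both parts have the best possible form. Since $\dim\cK_{n,\Lambda}=O(n)$, and $\Omega M$ has homology in infinitely many dimensions when $\dim M>0$, the range in a) cannot be more than linear. In b) the kernel can be non-trivial and survive up to degree $2n-1$, even for a del Pezzo surface; see section 7.
\end{rem}

We make maps holomorphic by inserting rational curves. This idea is due to Gournay \cite{Gou}, following Donaldson \cite{Don}. The semilinear form of the equation comes from \cite{DGX}, and insertion in conjugate pairs is used in \cite{Wu}. Ramified spheres, taken from several local families at once, appear in \cite{Ber}. The new analytic point is a local inverse to $\db$ whose bounds are the same for all maps and at all scales.

In section 2 we measure the complexity of a map by a configuration of points. In section 3 we turn a family of complexity $n$ into rational maps of degree $O(n)$. Section 4 fills loops of length $L$ with complexity $O(L)$, and section 5 deforms an arbitrary family to such fillings. The theorems are proved in section 6. Section 7 concerns connected components.

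Unless otherwise stated $X$ is rationally connected. We use this only through two facts \cite[2.1 and 2.3]{Kol2}: $X$ is simply connected, and through each point passes a map $\CP^1\to X$ which pulls $TX$ back to an ample bundle. The symbols $C$, $O(\cdot)$, $\lesssim$, $\asymp$ refer to constants independent of $n$, of $L$ and of the family considered.

\section{Configurations and the maps they control.}

For a non-empty finite set $S\subset\C$ let $d(z)$ be the distance from $z$ to $S$, and put
\[
\rho(z)=\rho_S(z)=\max_{a\ne b\in S}\rho_{ab}(z),\qquad
\rho_{ab}(z)=\frac{|a-b|}{(|z-a|+|z-b|)^2}.
\]
For a single point $\rho=0$. Otherwise we have
\begin{equation}\label{eq:rho}
\rho_{ab}\asymp\frac{|a-b|}{(|a-b|+|z-a|)^2},\qquad
\rho_{ab}\le\frac1{|z-a|+|z-b|},\qquad
|\nabla\log\rho|\le\frac2d .
\end{equation}

\begin{prop}\label{prop:rho}
{\rm a)} $\int_\C\rho^2\lesssim|S|$ and $\int_\R\rho\lesssim|S|$.

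{\rm b)} Suppose that the annulus $r<|z-c|<R$ misses $S$, that its boundary circles meet $S$, and that $c$ is in the convex hull of the points of $S$ which it surrounds. (We allow $r=0$, and $R=\infty$ with no outer circle.) Then for $2r\le|z-c|\le R/2$, $z\ne c$,
\[ d(z)\asymp|z-c|,\qquad \rho(z)\asymp r/|z-c|^2+1/R. \]

{\rm c)} Let $z\notin S$ and let $a$ be a nearest point of $S$. Among the distances from $a$ to points of $S$, let $r$ be the largest which is at most $d=d(z)$, and $R$ the smallest which exceeds $d$, or $\infty$. Then $r/d+d/R\lesssim\rho(z)d$.
\end{prop}

\begin{proof}
a) List $S$ as $a_1,a_2,\dots$, choosing each $a_j$ as far as possible from the set of its predecessors. Let $\delta_j$ be this distance, with $\delta_1=\infty$; the $\delta_j$ do not increase. Given $a\neq b$, put $s=|a-b|/3$. Every point of $S$ is within $s$ of some $a_j$ with $\delta_j\ge s$. Choose such points for $a$ and for $b$. They are distinct, and the later one has $s\le\delta_j\le5s$. Hence
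$\rho\lesssim\max_{j>1}\delta_j/(\delta_j+|z-a_j|)^2$, and each term contributes $O(1)$ to either integral.

b) The estimate for $d$ is clear. A pair of inner points gives at most $2r/|z-c|^2$, and any other pair at most $2/R$. For the lower bound use two inner points at distance at least $r$, and an inner point together with a point of the outer circle.

c) Use the two pairs which define $r$ and $R$.
\end{proof}

Thus $\rho d$ is small only deep inside a long annulus free of $S$. Let $\bf H$ be the closed upper half-plane. We do not distinguish in notation between a divisor and its support.

\begin{defn}
Let $Y$ be a compact metric space. Let $F_y:{\bf H}\to X$, $y\in Y$, be locally Lipschitz maps tending to $x_0$ at infinity. The family is {\em $(n,A)$-controlled} if there is a continuous map $y\mapsto S_y$ to $\Sym^n\C$ such that:

(1) $|dF_y|\le A\rho_{S_y}$ almost everywhere;

(2) $F_y(z)$ is continuous in $(y,z)$ wherever $z\notin S_y$;

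(3) for some $\Lambda$ and all $y$, $|dF_y|\le\Lambda$ in the strip $\im z\le1/\Lambda$.
\end{defn}

Spheres may appear or disappear where points of $S_y$ collide. No bound on $\Lambda$ is required. By equicontinuity the family is jointly continuous in the strip and at $\infty$, so the boundary loops depend continuously on $y$.

Adding points to $S_y$ preserves the conditions. Since $\Sym^n\C\cong\C^n$, a configuration defined over a closed subset of $Y$ extends over $Y$. So a family which is controlled on each of finitely many closed sets covering $Y$ is controlled by the sum of the configurations.

Call $S$ {\em symmetric} if it is invariant under conjugation and misses $\R$.

\begin{prop}\label{prop:sym}
An $(n,A)$-controlled family is $(2n,CA)$-controlled by symmetric configurations.
\end{prop}

\begin{proof}
Put $\epsilon=1/(2\Lambda)$ and replace each point $a$ by the two points $a^\pm=\re a\pm i\max(|\im a|,\epsilon)$. Condition (2) persists. Consider a pair $a,b$ in which $a$ has been moved. If $|a-b|\ge4\epsilon$, moving the points by at most $\epsilon$ changes $\rho_{ab}$ by a bounded factor. Otherwise use $\rho_{a^+a^-}\asymp\epsilon/(\epsilon+|z-a|)^2$. Up to a constant, this dominates $\rho_{ab}$ for $|z-a|\ge\epsilon$, and it dominates $|dF_y|$ for $|z-a|<\epsilon$ by (3).
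\end{proof}

\begin{prop}\label{prop:rat}
A map of a finite complex to $\rat_n$ is homotopic in $\rat_n$ to a $(Cn,C)$-controlled family.
\end{prop}

\begin{proof}
Choose homogeneous coordinates $l_0,\dots,l_N$ in which $x_0=(1,\dots,1)$. Let $Z(u)$ be the pull-back by $u$ of the divisor $\prod_{i\le j}(l_i+l_j)=0$. Its degree is $p\deg u$, where $p=(N+1)(N+2)/2$.

We claim that $|du|\lesssim\rho_S$ whenever $S\supset Z(u)$. It suffices to bound the spherical derivative of each $f=l_i(u)/l_j(u)$. Outside $S$ this function omits $0,-1,\infty$. The Schwarz--Pick lemma gives $|df|\lesssim1/d$, which is enough unless $\rho d$ is small.

If $\rho d$ is small at $z$, take $a,r,R$ as in Proposition~\ref{prop:rho}c), and a large constant $T$. By the same lemma, $f$ sends the circles of radii $Tr$ and $R/T$ about $a$ into two discs of radius $O(1/\log T)$. All values outside these discs are taken equally often between the circles, and one of them is omitted. So the image of the region between the circles lies in the two discs. Being connected, it has small diameter. Cauchy's formula now gives $|df(z)|\lesssim r/d^2+1/R\lesssim\rho(z)$. The cases $r=0$ and $R=\infty$ follow by passing to the limit.

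The divisor $Z(u)$ jumps when the degree drops. We deal with this as in \cite[Proposition 2.1]{Mos}. The family lies in some $\cK=\cK_{n,\Lambda}$, and all $Z(u)$ with $u\in\cK$ lie in one closed disc $V\subset\C$. Put
\[ \widetilde\cK=\{(u,S)\in\cK\times\Sym^{pn}V:\ S\ge Z(u)\}. \]
Suppose $u_j\to u$ in $\cK$. Along a subsequence, the normalized coprime forms defining $u_j$ converge to those defining $u$, multiplied by a form $g$. Then $Z(u_j)\to Z(u)+p\operatorname{div}g$, and $u_j\to u$ locally uniformly off the zeros of $g$. Hence $\widetilde\cK$ is closed, and the tautological family over it is $(pn,C)$-controlled.

Evaluation at $2n+1$ real points identifies $\cK$, and with it $\widetilde\cK$, with compact semialgebraic sets. The fibres of $\widetilde\cK\to\cK$ are symmetric powers of $V$. A surjection of compact polyhedra with contractible, locally contractible fibres is a weak equivalence \cite{Sm}. So the family lifts to $\widetilde\cK$ up to homotopy.
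\end{proof}

\section{Making a controlled family holomorphic.}

\begin{prop}\label{prop:corr}
For all $A,\epsilon>0$ there is a constant $C$ with the following property. Let $F_y$, $y\in Y$, be an $(n,A)$-controlled family with boundary loops in $M$. Let $\tau:Y\to[0,1]$ be continuous, and suppose that $F_y$ is holomorphic whenever $\tau(y)<1$. Then there is a continuous map $u:Y\to\rat_{Cn}$ such that $u_y$ is $\epsilon$-close to $F_y$ on $\RP^1$, and $u_y=F_y$ when $\tau(y)=0$.
\end{prop}

The proof occupies this section. Extend $F=F_y$ to $\CP^1$ by reflection, and take $S=S_y$ symmetric. Put $e=2\dim_\C X+1$ and $\kappa=1/(400e)$. An integer $m$ and a number $\omega_0\in(0,1)$ will be fixed in Proposition~\ref{prop:lin} in terms of $e$ alone. A large number $B\ge1$ will be chosen last.

\smallskip
{\em The spheres.} Take a rational curve sending $0$ to a given point of $X$ and pulling $TX$ back to an ample bundle, and precompose it with $\zeta^{m+1}$. The resulting map $g$ has constant $m$-jet at $0$, and $H^1(g^*TX\otimes{\mathcal O}(-m-1))=0$. Taking the $m$-jet at $0$ is therefore a submersion on the space of maps near $g$ (see \cite[II.1]{Kol1}). So for $x$ in a coordinate ball about the given point, and for small vectors $c=(c_1,\dots,c_m)$, there is a holomorphic family of maps $\Gamma(x,c,\cdot):\CP^1\to X$ with
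\[ \Gamma(x,c,\zeta)=x+\sum_{j=1}^m c_j\zeta^j+\zeta^{m+1}\Theta(x,c,\zeta) \]
near $\zeta=0$, where $\Theta$ is holomorphic.

Take a fine triangulation of $X$. For $0\le i<e$ let $U_i$ be the union of the open stars, in the barycentric subdivision, of the barycentres of the $i$-simplices. The stars forming $U_i$ are disjoint. Assign to each star a ball as above containing its closure. Choose continuous functions $\varphi_i:X\to[0,1]$, compactly supported in $U_i$, such that the interiors of the sets $\{\varphi_i=1\}$ cover $X$. It is important that the number $e$ of these sets does not depend on $m$.

\smallskip
{\em The places where spheres are inserted.} Put
\[ \ell=\min\Bigl(d,\frac1{B\rho}\Bigr),\qquad \omega=B\rho\ell=\min(1,B\rho d),\qquad \delta=A/B . \]
Then $\ell|dF|\le\delta\omega$. By \eqref{eq:rho}, $\ell$ is $2$-Lipschitz, and on the disc of radius $\ell(z)/10$ about $z$ the function $\omega$ is within a factor $2$ of $\omega(z)$. Note that $\omega$ tends to $0$ at the points of $S$ and at $\infty$.

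For a dyadic square $Q$ let $b_Q$ be its centre, $r_Q$ its side, and $D_Q$ the disc of radius $r_Q/100$ about $b_Q$. Let $i(Q)$ be the number of its column, among squares of the same size, modulo $e$. Fix a continuous function $h$ with values in $[0,1]$, equal to $1$ on $[1/2,2]$ and to $0$ outside $(1/4,4)$. For $Q\subset{\bf H}$ put
\[
\mu_Q=h\Bigl(\frac{r_Q}{\kappa\ell(b_Q)}\Bigr)\,
h\Bigl(\min\Bigl(1,\frac{\omega(b_Q)}{\omega_0}\Bigr)\Bigr)\,\varphi_{i(Q)}(F(b_Q)),
\qquad \lambda_Q=\min(1,2\mu_Q),
\]
with $\mu_Q=0$ if $b_Q\in S$. Give conjugate squares equal weights. The weights are continuous in $y$. Call $Q$ {\em active} if $\mu_Q>0$.

The discs of active squares are disjoint. Indeed, suppose two of them meet and $r_{Q'}\le r_Q$. Then $\ell(b_{Q'})\ge0.8\,\ell(b_Q)$, so $r_{Q'}>r_Q/20$. But the centres of distinct dyadic squares are at least $r_{Q'}/2$ apart, and this exceeds $r_Q/50$.

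For an active square $\int_{D_Q}\rho^2\gtrsim(\kappa\omega_0/B)^2$. By Proposition~\ref{prop:rho}a) there are $O(B^2n)$ active squares. Finally, if $\delta$ is small, then
\begin{equation}\label{eq:near}
\omega(z)\ge\omega_0\quad\Longrightarrow\quad
\mu_Q=1\ \text{ for some $Q$ with }\ |b_Q-z|\le\ell(z)/100 .
\end{equation}
To see this for $z\in{\bf H}$, take a row of $e$ squares starting at $z$, with side within a factor $\sqrt2$ of $\kappa\ell(z)$. On this row $F$ varies by $O(\delta)$, so some $\varphi_i\circ F$ is identically $1$ there.

\smallskip
{\em The linear problem.} Put $\nu=(N+1)^2$. The unknowns are a continuous function $w:\C\setminus S\to\C^\nu$, with $\db w$ locally bounded, and vectors $a_{Q,j}\in\C^\nu$, $1\le j\le m$, which vanish unless $\lambda_Q=1$. Let $\chi_Q$ be a rescaled copy of a fixed radial cut-off function, supported in $D_Q$ and equal to $1$ on the concentric disc of half the radius. Put
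\[
P_Q=\sum_{j=1}^m a_{Q,j}\Bigl(\frac{r_Q}{z-b_Q}\Bigr)^j,\qquad
\cD(w,a)=\db w+\sum_QP_Q\,\db\chi_Q ,
\]
\[
\|(w,a)\|=\sup\frac{|w|}{\sqrt\omega}+\sup|a_{Q,j}|,\qquad
\|\eta\|'=\operatorname*{ess\,sup}\frac{\ell|\eta|}{\sqrt\omega}.
\]

\begin{prop}\label{prop:lin}
There are $m$, $\omega_0$ and $C_0$, depending only on $e$, such that whenever \eqref{eq:near} holds there are linear operators $G=G_y$, commuting with conjugation, with
\[ \|G\eta\|\le C_0\|\eta\|',\qquad \|\cD G\eta-\eta\|'\le\tfrac14\|\eta\|' . \]
Suppose moreover that $y_j\to y$, that the norms $\|\eta_j\|'$ are bounded, and that $\eta_j\to\eta$ weakly on compact subsets of $\C\setminus S_y$. Then $G_{y_j}\eta_j\to G_y\eta$, locally uniformly on $\C\setminus S_y$ and in each coefficient $a_{Q,j}$.
\end{prop}

\begin{proof}
The functions
\[ \beta_Q={\bf 1}_Q\cdot\max\bigl(0,1-|\log_2(r_Q/\kappa\ell)|\bigr) \]
add up to $1$ almost everywhere. Each is continuous in $y$. It vanishes unless $y$ lies in the interior of the closed set $Y_Q$ defined by $1/3\le r_Q/\kappa\ell(b_Q)\le3$.

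Fix $Q$ and $y\in Y_Q$, and let $\eta$ be supported in $Q$ with $\|\eta\|'\le1$. Let
\[ W_0(z)=\frac1\pi\int\frac{\eta(\zeta)}{z-\zeta} \]
be its Cauchy transform, so that $\db W_0=\eta$. We construct an approximate solution of $\cD(w,a)=\eta$. Implied constants depend only on $e$.

{\em Case 1: $\omega(b_Q)\ge\omega_0$.} Write $\ell$ for $\ell(b_Q)$. Choose by \eqref{eq:near} a square $Q'$ with $\mu_{Q'}=1$ and centre $b$ within $\ell/100$ of $b_Q$. Put
\[
W(z)=\frac1\pi\int\Bigl(\frac{\zeta-b}{z-b}\Bigr)^m\frac{\eta(\zeta)}{z-\zeta}
=W_0(z)-\sum_{j=1}^m\frac1{\pi(z-b)^j}\int(\zeta-b)^{j-1}\eta(\zeta).
\]
Define $a$ by $P_{Q'}=W-W_0$. Let $\psi$ be a cut-off function equal to $1$ within $\ell/20$ of $b_Q$ and to $0$ beyond $\ell/10$, and put $w=\psi W-\chi_{Q'}P_{Q'}$. Then $w$ has no pole, $\|(w,a)\|$ is bounded in terms of $e$ and $m$, and
\begin{equation}\label{eq:err}
\cD(w,a)-\eta=W\,\db\psi .
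\end{equation}
For $\zeta\in Q$ and $z$ in the support of $\db\psi$ we have $|\zeta-b|\le\ell/50$ and $|z-b|\ge\ell/25$. So the error \eqref{eq:err} has norm $O(2^{-m})$.

{\em Case 2: $\omega(b_Q)<\omega_0$.} Write $d$ for $d(b_Q)=\ell(b_Q)$. Let $p\in S$ be nearest to $b_Q$, take $r,R$ from Proposition~\ref{prop:rho}c), and put $t=|z-p|/d$. Let $T$ be large, and let $\omega_0$ be small compared with $1/T$. Since $r/d+d/R\lesssim\omega_0/B$, on the annulus $1/(2T)\le t\le2T$ we have
\[ \ell(z)=d(z)\asymp td,\qquad \omega(z)\asymp B\Bigl(\frac r{td}+\frac{td}R\Bigr). \]
If $r/d\ge d/R$, put $W=W_0$. Then $|W|\lesssim\sqrt{\omega(b_Q)}\min(1,1/t)$ and $\omega(z)\gtrsim\omega(b_Q)/t$. Otherwise put $W=W_0-W_0(p)$. Then $|W|\lesssim\sqrt{\omega(b_Q)}\min(1,t)$ and $\omega(z)\gtrsim t\,\omega(b_Q)$. In both cases
\[ |W|/\sqrt\omega\lesssim\min(t,1/t)^{1/2}. \]
Let $\psi$ be supported in the annulus and equal to $1$ for $1/T\le t\le T$, with $|\nabla\psi|\lesssim1/(td)$. Put $w=\psi W$ and $a=0$. Then $\|(w,a)\|\lesssim1$, equation \eqref{eq:err} holds, and the error has norm $O(T^{-1/2})$.

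In each case we have obtained a linear operator on bounded functions on $Q$, whose values are supported in a fixed compact subset of $\C\setminus S_y$. The {\em same} operator satisfies these estimates, with doubled constants, for all nearby parameters. In Case 1 the equality $\lambda_{Q'}=1$ also persists. Average these operators by a partition of unity on $Y_Q$ to get $G_Q$, and put $G\eta=\sum_QG_Q(\beta_Q\eta)$.

We count the squares contributing at a given $y$ and $z$. In Case 1, $r_Q\asymp\ell(z)$ and $|b_Q-z|\lesssim\ell(z)$, so there are $O(1)$ of them. Likewise $O(1)$ squares contribute to each coefficient $a_{Q',j}$. In Case 2, $1/T\lesssim r_Q/d(z)\lesssim T$. Moreover, any point $p'\in S_y$ nearest to $z$ is surrounded by the annulus, because $R$ is much larger than $Td$. Hence $|b_Q-p'|\lesssim r_Q$. This leaves $O(1)$ squares of each size, and $O(\log T)$ in all. Therefore
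\[ \|\cD G\eta-\eta\|'\lesssim(2^{-m}+T^{-1/2}\log T)\,\|\eta\|'. \]
Choose $m$ and $T$ to make this at most $\frac14\|\eta\|'$, and then choose $\omega_0$. The same count gives $C_0$.

The sum defining $G$ is locally finite in $(y,z)$ for $z\notin S_y$. The Cauchy transform takes bounded weakly convergent sequences on $Q$ to uniformly convergent ones. This proves the continuity statement. Finally, replace $G$ by the average of $G$ and its conjugate.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:corr}]
Regard $w\in\C^\nu$ as a matrix. For $p\in X$ and small $w$, let $\Phi(p,w)$ be the point of $X$ near $p$ which has the same orthogonal projection to the projective tangent space at $p$ as $(1+w)p$. The map $\Phi$ is smooth and commutes with conjugation. It is a holomorphic submersion in $w$, and $\Phi(p,0)=p$. Write $\Phi_p,\Phi_w$ for its partial derivatives, and $\Phi_w^+=\Phi_w^*(\Phi_w\Phi_w^*)^{-1}$ for a right inverse of $\Phi_w$.

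Put $\theta=\tau(y)\theta_0$ with $\theta_0$ small. If $\theta=0$ let $u=F$. Otherwise, for conjugation-invariant $(w,a)$ with $\|(w,a)\|\le\theta^{m+1/2}$, let $v=\Phi(F,w)$. Put $u=v$ outside the discs of active squares. For an active $Q\subset{\bf H}$, use the coordinates and the family $\Gamma$ of the star in $U_{i(Q)}$ containing $F(b_Q)$. Set
\[
J=\Phi_w(F(b_Q),0),\qquad c_j=\theta^{-j}Ja_{Q,j},\qquad
\zeta=\frac{\theta\lambda_Qr_Q}{z-b_Q}.
\]
Then $|c|\lesssim\theta^{1/2}$ and $\sum c_j\zeta^j=JP_Q$. On the inner half of $D_Q$ put $u=\Gamma(v,c,\zeta)$. On the remaining ring $|\zeta|\le200\,\theta$, and we put
\[ u=v+\chi_Q\bigl(JP_Q+\zeta^{m+1}\Theta(v,c,\zeta)\bigr). \]
In the lower half-plane use the conjugate formulas.

The map $u$ is holomorphic off $S$ provided that $\db v=-\sum_QV_Q\,\db\chi_Q$, where
\[ V_Q=(1+\chi_Q\zeta^{m+1}\Theta_x)^{-1}(JP_Q+\zeta^{m+1}\Theta). \]
(The chain rule applies since $w$ is locally in $W^{1,q}$ for all finite $q$.) Now $\db v=\Phi_w\db w+(\Phi_p\,dF)^{0,1}$. So it suffices to solve $\cD(w,a)=\cN(w,a)$, where
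\[
\cN(w,a)=-\Phi_w^+\Bigl((\Phi_p\,dF)^{0,1}+\sum_Q(V_Q-\Phi_wP_Q)\,\db\chi_Q\Bigr).
\]
No derivative of $w$ occurs in $\cN$.

The following constants are independent of $B$ and $\theta$. Since $\ell|dF|\le\delta\omega$, the first term of $\cN$ has Lipschitz constant $O(\delta)$. At $w=0$ it has norm $O(\delta)$, and it vanishes there if $\tau<1$. On the rings $\ell|\db\chi_Q|/\sqrt\omega=O(1)$, and $V_Q-\Phi_wP_Q$ is the sum of $(J-\Phi_w)P_Q$ and a term divisible by $\zeta^{m+1}$. Here $J-\Phi_w=O(\delta+|w|)$. The term divisible by $\zeta^{m+1}$ is $O(\theta^{m+1})$, and its derivatives in $(w,a)$ are $O(\theta)$, because $\partial c/\partial a=O(\theta^{-m})$.

Choose $B$ so large that $\delta\le\theta_0^{m+1}$ and \eqref{eq:near} holds. Then $\|\cN(0)\|'\lesssim\theta^{m+1}$ for every $y$, and $\cN$ has Lipschitz constant $O(\theta_0)$. So, if $\theta_0$ is small,
\[ \eta\longmapsto\eta-\cD G\eta+\cN(G\eta) \]
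maps the set of invariant $\eta$ with $\|\eta\|'\le\theta^{m+1/2}/C_0$ to itself and contracts it by a factor $1/2$. At the fixed point, $(w,a)=G\eta$ solves the equation.

Near $S\cup\{\infty\}$ there are no active discs, and $w\to0$. The singularities of $u$ are therefore removable, and $u(\infty)=x_0$. On $\RP^1$ we have $u=v$, which is $\epsilon$-close to $F$ for small $\theta_0$.

The homology class of $u$ is that of $F$ plus, for each active square, the class of a sphere from one of the finitely many families $\Gamma$ or their conjugates. The area of $F$ is $O(A^2\int\rho^2)$. Hence $\deg u=O((A^2+B^2)n)$.

It remains to check continuity. By conditions (1) and (2), $dF_y$ is weakly continuous in $y$ off $S_y$. It enters $\cN$ linearly. The term of a square $Q$ tends to zero when $\theta\lambda_Q\to0$. By Proposition~\ref{prop:lin}, each iterate of the contraction starting from $0$ is therefore weakly continuous in $y$. The iterates converge at a uniform rate, so $w_y(z)$ is jointly continuous off $S_y$. It tends to zero at $\infty$ uniformly in $y$.

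By compactness of $Y$, the active discs stay in a bounded region, in which $\ell$ is bounded below near $\R$. Also $D_Q$ is at distance at least $r_Q/3$ from $\R$. So these discs and the sets $S_y$ avoid a fixed neighbourhood of $\RP^1$. On this neighbourhood $u=\Phi(F,w)$ is jointly continuous.
\end{proof}

\section{Fillings of Lipschitz loops.}

The map $\Omega M\to\Omega X$ need not be null-homotopic, so loops cannot in general be filled by discs continuously. Controlled fillings do exist, because spheres are allowed to disappear. We say that a map is {\em supported} in a set if it equals $x_0$ outside that set.

\begin{prop}\label{prop:fold}
Let $F,F'$ be $(n,A)$-controlled families with the same boundary loops in $X$, and let $F'$ be supported in $\im z\le h$, where $h>0$. Then they are joined by a $(3n,A)$-controlled homotopy which fixes the boundary loops. If both are supported in a rectangle $I\times[0,h]$, the homotopy is supported in $I\times[0,3h]$.
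\end{prop}

\begin{proof}
For $0\le t\le h$ send $x+is$ to
\[
\begin{cases}
F'(x+is), & s\le t,\\
F'(x+i(2t-s)), & t\le s\le2t,\\
F(x+i(s-2t)), & s\ge2t .
\end{cases}
\]
This family is controlled by the configuration of $F'$, its reflection, and the translated configuration of $F$. At $t=h$ the map equals $F'$ below the line $s=h$, and $x_0$ on that line. Now shrink the part above the line, together with the last two configurations, by homotheties towards a point of the line (a point over $I$, if $I$ is given). Away from this point the maps converge to $F'$, since they tend to $x_0$ at infinity uniformly.
\end{proof}

For a positive integer $L$, let $\Lip_L\subset\Omega_L$ be the compact space of $1$-Lipschitz maps $\R\to M$ supported in $[0,L]$.

\begin{prop}\label{prop:fill}
There is a $(CL,C)$-controlled family $E(\gamma)$, $\gamma\in\Lip_L$, supported in $[0,L]\times[0,C]$, such that $E(\gamma)$ has boundary loop $\gamma$.
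\end{prop}

\begin{proof}
First consider the compact space of all loops in $X$ with a given Lipschitz constant, supported in a given interval $I$. Near one such loop we get a continuous family of fillings by moving to that loop along geodesics, and then using a fixed Lipschitz null-homotopy. Patch finitely many such families one after another, using Proposition~\ref{prop:fold} and partitions of unity. The result is a controlled family of fillings $E^0$, supported in a rectangle over $I$. We will use $E^0$ only for one Lipschitz constant and, up to translation, finitely many intervals.

Next we make $\gamma$ visit $x_0$ frequently. Take the functions $\varphi_i$ of section 3. Choose Lipschitz homotopies $g_i$ in $X$ from the inclusion of the support of $\varphi_i$ to the constant map $x_0$. For each integer $0<j<L$, reparametrize $\gamma$ so that it rests at $\gamma(j)$ on $[j-1/4,j+1/4]$. In this interval insert $e$ excursions at fixed times. The $i$th follows $g_i(\gamma(j),\cdot)$ up to time $\min(1,2\varphi_i(\gamma(j)))$ and returns. Call its turning time a {\em node} of weight $\varphi_i(\gamma(j))$, and call $0$ and $L$ nodes of weight $1$.

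The new loop $\hat\gamma$ equals $x_0$ at nodes of weight at least $1/2$. Consecutive nodes of weight $1$ are less than $2$ apart. The evident homotopy from $\gamma$ to $\hat\gamma$ is uniformly Lipschitz and continuous in $\gamma$. We place it in the strip $0\le\im z\le1$, where it is controlled by the points $0,1,\dots,L$. It remains to fill $\hat\gamma$.

Let $p<q$ be nodes with $q-p\le2$ and with $j$ nodes between them. Put $c_j=1-2^{-j-1}$. Over the closed set where $p$ and $q$ have weight at least $1/2$, we construct controlled fillings $E_{pq}$ of $\hat\gamma|_{[p,q]}$, supported over $[p,q]$, such that:
\begin{quote}
if a node $t$ between $p$ and $q$ has weight at least $c_j$, then $E_{pq}$ consists of $E_{pt}$ and $E_{tq}$ placed side by side.
\end{quote}
For $j=0$ take $E^0$. For $j>0$ let $\mu$ be the largest weight of a node in between. Where $\mu\ge c_{j-1}$, place $E_{pt}$ and $E_{tq}$ side by side, for any $t$ of weight at least $c_{j-1}$. By induction the result $E'$ does not depend on $t$. Let $E_{pq}$ be $E^0$ for $\mu\le c_{j-1}$ and $E'$ for $\mu\ge c_j$. In between, use the homotopy of Proposition~\ref{prop:fold}, with $\mu$ as the time. Since $j\le3e$, the sizes of the configurations, the constants and the heights of the supports stay bounded.

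Now cut $[0,L]$ at the nodes of weight $1$ and place the corresponding $E_{pq}$ side by side. Cutting only at some of these nodes, with gaps at most $2$, gives the same map. Hence $\Lip_L$ is covered by finitely many closed sets, on each of which the filling is given by one formula. It is controlled by the sum of the configurations of all the $O(L)$ families $E_{pq}$, each extended over $\Lip_L$.
\end{proof}

\section{Shortening the necks.}

A rational loop of degree $n$ has length $O(n)$, but it may vary on widely separated scales. We have to bring these scales together.

\begin{prop}\label{prop:neck}
For each $A$ there is a constant $C$ with the following property. Let $F$ be an $(n,A)$-controlled family with boundary loops in $M$, and let $L\ge Cn$ be an integer. Then $F$ is joined to a family $E(g_y)$, with $g:Y\to\Lip_L$ continuous, by a $(CL,C)$-controlled homotopy which only reparametrizes the boundary loops.
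\end{prop}

\begin{proof}
{\em Step 1: clusters.} Take $S$ symmetric. For a non-empty conjugation-invariant $K\subset S$, let $c_K$ be the midpoint of the interval spanned by $\re K$. Let $r_K>0$ be the largest distance from $c_K$ to a point of $K$, and $R_K$ the distance from $c_K$ to $S\setminus K$. Since $c_K$ lies in the convex hull of $K$, we have $r_K\le\operatorname{diam}K\le2r_K$. Call $K$ a {\em cluster} if $R_K>100r_K$; in particular $S$ is one.

Two clusters which meet are nested, so there are $O(n)$ clusters. If $K'\subsetneq K$, then $R_{K'}\le\operatorname{diam}K$, and the disc $|z-c_{K'}|\le R_{K'}/4$ lies in $|z-c_K|<2r_K$. For disjoint clusters the discs $|z-c_K|\le R_K/4$ are disjoint. So the {\em necks}
\[ 2r_K<|z-c_K|<R_K/4,\qquad K\ne S, \]
are disjoint. Their complement has one component for each cluster $K$, which we call the {\em body} of $K$. It lies just inside the neck of $K$, or is unbounded if $K=S$.

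For $K\ne S$ and $0\le t\le1$ put
\[
\alpha=2r_K,\quad \beta=\frac{R_K}4,\quad \mu=\Bigl(\frac{R_K}{100r_K}\Bigr)^t,\quad
f_\alpha(s)=\frac{s/\beta-\alpha/s}{1-\alpha/\beta}.
\]
The function $f_\alpha$ maps $[\alpha,\beta]$ increasingly onto $[-1,1]$. Let $\psi_K$ be the radial homeomorphism about $c_K$ which multiplies radii $s\le\alpha$ by $\mu$, fixes radii $s\ge\beta$, and on the neck sends $s$ to $s'$, where $f_{\mu\alpha}(s')=f_\alpha(s)$. Let $\psi$ be the composite of all the $\psi_K$, smaller clusters first. It depends continuously on $(y,t)$. Indeed, the radii $r_K$ are bounded below, so a cluster can appear or disappear only when $R_K=100r_K$, and then $\psi_K$ is the identity.

\smallskip
{\em Step 2: the family $F\circ\psi^{-1}$ is controlled by $\psi(S)$.} Conditions (2) and (3) are clear by compactness. For (1) we show that
\begin{equation}\label{eq:pull}
\rho_S\,|dz|\lesssim\psi^*(\rho_{\psi(S)}\,|dz|).
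\end{equation}
On the body of $K$ the map $\psi$ is a similarity. As \eqref{eq:pull} is invariant under similarities, we may take it to be the identity. Then $\psi$ moves the points of a maximal proper subcluster $K'$ by at most $0.03R_{K'}$, and fixes the points of $K$ lying in no such subcluster. Call a pair $a,b\in K$ {\em split} if it lies in no proper subcluster. For a split pair, and $z$ in the body, $\psi$ changes $|a-b|$, $|z-a|$ and $|z-b|$ by bounded factors.

The other pairs are dominated by split ones. If $a,b\in K'$, then $\rho_{ab}(z)\lesssim\rho_{ab'}(z)$, where $b'\in K\setminus K'$ is nearest to $c_{K'}$. If $a\notin K$, then $\rho_{ab}(z)\lesssim1/R_K$. This is dominated by the contribution of a pair realizing the diameter of $K$, and such a pair is split. This proves \eqref{eq:pull} on the bodies.

On the neck of $K$ we have $\rho_S\asymp\alpha/s^2+1/\beta$. Normalize $\psi$ on the adjacent outer body. A diameter of $K$, and a pair joining $K$ to the nearest other point, give $\rho_{\psi(S)}\gtrsim\mu\alpha/s'^2+1/\beta$. In the radial direction \eqref{eq:pull} follows from $df_\alpha\asymp(\alpha/s^2+1/\beta)\,ds$. In the angular direction it follows from $\mu\ge1$ and
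\[ (\alpha/s+s/\beta)^2\asymp f_\alpha(s)^2+\alpha/\beta. \]

\smallskip
{\em Step 3: the configuration at $t=1$.} Let $d_1$ be the distance to $\psi(S)$ at $t=1$, and let $I=[c_S-4r_S,c_S+4r_S]$. We claim that
\begin{equation}\label{eq:short}
\int_I\frac{dx}{d_1(x)}\lesssim n .
\end{equation}
We use the normalizations and displacement bounds of Step 2. The image of a neck is now the annulus $R_K/50<s'<R_K/4$, and $d_1\gtrsim R_K$ on it. So each neck contributes $O(1)$. When $\psi$ is normalized on the body of $K$, the points outside $K$ are sent at least $25r_K$ away from $c_K$. Hence $d_1\gtrsim d$ on that body.

By Proposition~\ref{prop:rho}a), it is now enough to see that $\rho d\gtrsim1$ at every $x\in I$ lying in a body. Suppose that $\rho d$ is very small at a real point $x$. Then Proposition~\ref{prop:rho}c) gives a set $K\subset S$ at distance $d$ from $x$, of diameter much less than $d$, with all other points of $S$ much farther away. Since $x$ is real, $K$ is conjugation-invariant. So $K$ is a cluster. Then $x$ lies in its neck, or outside $I$ if $K=S$. This proves \eqref{eq:short}.

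In the coordinate $\xi=r_S/(z-c_S)$ our maps are $O(A)$-Lipschitz for $|\xi|\le1/3$. Precompose them with a radial homotopy which collapses $|\xi|\le1/4$ to $0$ and fixes $|\xi|\ge1/3$. We reach a $(2n,C)$-controlled family $F^1$. Its boundary loops $\gamma$ are supported in $I$ and satisfy $|\gamma'|\le A_1/d_1$ for a constant $A_1\ge1$.

\smallskip
{\em Step 4: uniform speed.} Let $x(s)$ solve $x'=d_1(x)/A_1$, with $x(0)$ the left end of $I$. By \eqref{eq:short}, $g=\gamma\circ x$ belongs to $\Lip_L$. The function $q=\log x'$ is $1$-Lipschitz and tends to $+\infty$ at both ends of $\R$. For $0\le t\le1$ define homeomorphisms of $\C$ by
\[
\Xi_t(s+iv)=(1-t)x(0)+\int_0^s\exp((1-t)q)+iv\exp((1-t)q(s)).
\]
On each box of bounded size in a strip $|v|\le C$, the map $\Xi_t$ is a similarity composed with a uniformly bi-Lipschitz map.

Add the points $0,1,\dots,L$ to the configuration of $E(g)$. For $z$ in the rectangle supporting $E(g)$, we then have $\rho(z)\lesssim\rho_{ab}(z)$ for some $a,b$ at bounded distance from $z$. This follows from \eqref{eq:rho} if $\rho(z)\ge1$; otherwise use two neighbouring integers. Hence $E(g)\circ\Xi_t^{-1}$ is $(CL,C)$-controlled by the image of this configuration under $\Xi_t$. At $t=1$ it is $E(g)$. At $t=0$ its boundary loop is $\gamma$, and Proposition~\ref{prop:fold} joins it to $F^1$.
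\end{proof}

\section{The homotopy equivalence and the degree bounds.}

\begin{prop}\label{prop:speed}
A compact family in $\Omega M$ can be deformed, without increasing any length, to a family of loops of bounded length which run at unit speed from time $0$ until they stop. If the family lies in $\Omega_L$, the loops which start in $\Lip_L$ can be kept in $\Lip_L$.
\end{prop}

\begin{proof}
Subdivide $\RP^1$ finely, with $0$, $L$ and $\infty$ among the division points. On each interval replace a growing initial segment of the loop by the shortest geodesic, using constant speed inside $[0,L]$. Now the lengths are bounded by some $L'$, with $L'=L$ in the second case. The length $s(x)$ traversed up to time $x$ is continuous in the parameter. Write the loop as $g\circ s$, where $g$ has unit speed until it stops. Deform $s(x)$ linearly to $\max(0,\min(x,L'))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
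Let $L\ge\pi n$ be a sufficiently large constant multiple of $n$. Over $Y_0$, first perform the homotopy of Proposition~\ref{prop:rat}, then wait, and then perform that of Proposition~\ref{prop:neck}. Extend the resulting homotopy of loops over $Y$, inside $\Omega_L$. Finally apply Proposition~\ref{prop:speed}, and fill the loops of $\Lip_L$ by $E$. We obtain a homotopy $\gamma_t:Y\to\Omega_L$, $0\le t\le3$, starting at $\gamma$, such that:

a) over $Y_0\times[0,2]$ it is a continuous map to $\rat_n$;

b) over $Y_0\times[1,3]\cup Y\times\{3\}$ it consists of the boundary loops of a $(Cn,C)$-controlled family, which is holomorphic over $Y_0\times[1,2]$.

Apply Proposition~\ref{prop:corr} to this family, with $\tau=\min(t-1,1)$ and a fixed small $\epsilon$. Together with a), this gives a continuous map
\[ u:Z=Y_0\times[0,3]\cup Y\times\{3\}\longrightarrow\rat_{Cn}. \]
It equals $\gamma$ on $Y_0\times\{0\}$ and is $\epsilon$-close to $\gamma_t$. Linear interpolation in a Euclidean space containing $M$, followed by retraction to $M$, joins $u$ to $\gamma_t$ over $Z$ through loops of length $O(n)$. Let $\varrho$ be a deformation retraction of $Y\times[0,3]$ onto $Z$. Then $y\mapsto u(\varrho(y,0))$ is the required map.
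\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $X$ be rationally connected. Consider a map of a disc to $\Omega M$ whose boundary maps continuously to $\rat_\infty$, and hence to some $\rat_n$. By Proposition~\ref{prop:speed}, using a collar of the boundary, it is homotopic relative to the boundary to a family of bounded length. Theorem~\ref{thm:main} then moves it into $\rat_\infty$.

Conversely, suppose that $X$ is not rationally connected. By the existence of the maximal rationally connected fibration \cite[IV.5]{Kol1}, the following holds for $x_0$ outside a countable union of proper subvarieties. The union $V$ of $x_0$ and all rational curves through it is a smooth projective rationally connected variety, of dimension less than $\dim X$. Proper subvarieties are nowhere dense in $M$, so we can take $x_0\in M$. Then $V$ is real and has the same space $\rat_\infty$ as $X$.

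If $\rat_\infty\to\Omega M$ were a weak equivalence, then by the first part so would be $\Omega V(\R)\to\Omega M$. The components of $x_0$ in $V(\R)$ and in $M$ would be homotopy equivalent. This is impossible, as they are closed manifolds of different dimensions.
\end{proof}

The next statement is a relative form of a theorem of Gromov \cite{Gro}; compare \cite[section 5]{BMW}. We recall his argument.

\begin{prop}\label{prop:gromov}
Let $\pi_1(M,x_0)$ be finite. A map $(Y,Y_0)\to(\Omega M,\Omega_L)$ of a finite CW pair of dimension at most $k$ is homotopic, relative to $Y_0$, to a map into $\Omega_{C(L+k+1)}$.
\end{prop}

\begin{proof}
It suffices to deform all loops to length $O(k+1)$, while those over $Y_0$ keep length $O(L+1)$. Apply Proposition~\ref{prop:speed}. Lift the loops to the compact universal cover $\widetilde M$, triangulated so that the lifts of $x_0$ are vertices.

For small $\eta$, let $f:\widetilde M\to\widetilde M$ replace each barycentric coordinate $t$ by $\max(0,t-\eta)$ and renormalize. It sends all points close to $p$ into the smallest simplex containing $p$. Sample the paths at a fixed small spacing, apply $f$, and join consecutive points linearly. The resulting polygons are linearly homotopic to the paths.

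Polygons with $j$ sides, each side in a simplex, running from the basepoint to a lift of $x_0$, form a subcomplex of $\widetilde M^{j+1}$. Those over $Y_0$ lie in the subcomplex of polygons which stop after $O(L+1)$ sides. By cellular approximation of pairs, we may assume that every polygon has at most $k$ corners which are not vertices. Then all but $2k$ of its sides lie in the $1$-skeleton. Since $\widetilde M$ is simply connected, the identity is Lipschitz homotopic to a map which is constant on the $1$-skeleton. Apply this homotopy, adding the tracks of the two endpoints, and project to $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
By Proposition~\ref{prop:gromov} and Theorem~\ref{thm:main}, any map of a finite pair of dimension at most $n+1$ to $(\Omega M,\rat_n)$ can be moved into $\rat_{Cn}$ relative to the subcomplex. Apply this to spheres and to homotopies between them. For homology, apply it to the finite complexes carrying singular cycles and the chains which they bound.
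\end{proof}

\section{Connected components.}

For $g\in\pi_1(M,x_0)$, let $\deg g$ be the least degree of a rational loop representing $g$. The least length of a loop representing $g$ is comparable to the word length of $g$. So Crofton's formula and Theorem~\ref{thm:main}, with $Y$ a point, give the following.

\begin{prop}
On a rationally connected variety, $\deg g$ lies between two positive constant multiples of the word length of $g$.
\end{prop}

In particular, Theorem~\ref{thm:range}a) fails whenever $\pi_1(M,x_0)$ is infinite. We finish by showing that Theorem~\ref{thm:mos} has no literal extension, so that the constant factor in our statements is needed.

Let $X$ be the blow-up of $\CP^2$ at a pair of conjugate non-real points, in its anticanonical embedding. Then $M=\RP^2$. Let $l$ be the strict transform of the line through the two points; it has degree $1$. Take $x_0\in l(\R)$.

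\begin{prop}
For $k\le n<2k$, the loops which lie in $l(\R)$ and wind around it $k$ times form a non-empty open and closed subset of $\rat_n$.
\end{prop}

\begin{proof}
The set is clearly closed. It contains a real rational function of degree $k$ with real interlacing zeros and poles. A rational loop $u$ which is uniformly close to a member of the set crosses a line transversal to $l(\R)$ at least $k$ times. So $H\cdot u\ge k$, where $H$ is the class of a line in the plane. Now $-K_X=l+2H$. If $u$ were not contained in $l$, its degree would be $l\cdot u+2H\cdot u\ge2k>n$. So $u$ lies in $l$, and its winding number is $k$.
\end{proof}

Thus $\rat_n$ has at least $n/2$ components, while $\Omega\RP^2$ has two. For even $k$ these loops are null-homotopic, but they cannot be contracted through rational loops of degree less than $2k$.

\end{document}
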